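\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\gt}{\tilde g}
\newcommand{\eps}{\varepsilon}

\title{Spontaneous magnetisation of the four-dimensional\\
$n$-component $|\varphi|^4$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the weakly coupled $n$-component $|\varphi|^4$ model on $\Z^4$, for every $n\ge1$, on the low-temperature side of the critical point $\nu_c$ constructed by Bauerschmidt, Brydges and Slade. We prove that there is long-range order for every $\nu<\nu_c$, that the spontaneous magnetisation vanishes at $\nu_c$, and that at $\nu_c-t$ it is asymptotic to a multiple of $t^{1/2}(\log t^{-1})^{3/(n+8)}$ as $t\downarrow0$. The proof stops the renormalisation group flow before it reaches the correlation length. Stability estimates valid for all fields then determine the length of the coarse-grained spin, and the infrared bound controls its direction.
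\end{abstract}

\section{Introduction}

Four is the upper critical dimension for ferromagnets with $O(n)$ symmetry. Calculations from around 1970 \cite{LK69,WR73,BGZ73} predict logarithmic corrections to mean-field theory in this dimension. At distance $t$ from the critical point, the susceptibility in the disordered phase should be of order $t^{-1}(\log t^{-1})^{(n+2)/(n+8)}$, and the spontaneous magnetisation in the ordered phase should be of order $t^{1/2}(\log t^{-1})^{3/(n+8)}$. For the weakly coupled $|\varphi|^4$ model, the first prediction is a theorem. In this paper we prove the second, for all $n\ge1$.

For $n=1$, the critical theory was constructed in \cite{GK85,FMRS87}, and Hara and Tasaki \cite{HT87} obtained the logarithmic corrections in the disordered phase. Bauerschmidt, Brydges and Slade \cite{BBS-phi4} treated all $n\ge1$, using the method of \cite{BS1,BBS3,BS4,BS5}. The correlation length of order $p$ was analysed in \cite{BSTW}. Critical finite-size scaling is the subject of \cite{MPS} for the hierarchical model and of \cite{Park} on the torus. These works concern the critical point, its finite-size window, or the disordered phase.

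Less is known about the approach from the ordered phase. For $n=1$, correlation inequalities show that the transition is sharp \cite{ABF87} and continuous \cite{GPPS}. For the four-dimensional Ising model, Aizenman and Fern\'andez \cite{AF86} proved that the magnetisation is $t^{1/2}$ up to an undetermined power of $\log t^{-1}$. For $n\ge2$, the infrared bound \cite{FSS76} and Balaban's expansion \cite{Bal95} give long-range order at low temperature, but do not reach the critical point. To our knowledge, the logarithmic exponent of the spontaneous magnetisation has not been proved for any $n$. For $n\ge2$, we know of no earlier proof of the exponent $\frac12$, or of the fact that order begins where the susceptibility diverges.

The idea that we take from the stability analysis of Brydges and Slade \cite{BS4} is to control the effective interaction on all of field space with two norms. One norm is accurate near zero field. The other has a regulator which is blind to constant fields, because the quartic term has absorbed them. In \cite{BS4} this makes it possible to iterate the renormalisation group map. We use it to compare free energies across the whole range of possible magnetisations, in a volume so large that large fields are certain to occur. No expansion about an ordered state is needed, and so the Goldstone modes cause no difficulty.

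Several other ingredients have precedents. Our comparison of two trajectories is a finite-difference version of the derivative computation in \cite{BBS-log,BBS-phi4}; an off-critical hierarchical flow is studied in \cite{MPS}. Biskup and Chayes \cite{BC03} combined the infrared bound with a mean-field free energy, and concentration of block spins near the wells of a potential is used for $\varphi^4_3$ in \cite{CGW22}. We also recall a seminar announcement by M.~Lohmann of an analysis of the critical isotherm by one further expansion on top of the critical flow. We do not consider the critical isotherm.

The rest of this section defines the model, states the results that we quote, and outlines the argument. Our results are stated in Section~\ref{sec:main} and proved in Sections~\ref{sec:flow}--\ref{sec:thm}. Appendix~\ref{sec:app} contains Sobolev and Gaussian estimates.

\subsection{Object of study}

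Let $L$ be a large even integer, and let $\Lambda=\Z^4/L^N\Z^4$. For $g>0$ and $\nu,H\in\R$, let $\langle\cdot\rangle_{\nu,H,N}$ be the expectation for the probability measure on $(\R^n)^\Lambda$ with density proportional to
\begin{equation}
\exp\Big[-\sum_{x\in\Lambda}\Big(\tfrac14g|\varphi_x|^4+\tfrac12\nu|\varphi_x|^2+\tfrac12\varphi_x\cdot(-\Delta\varphi)_x-H\varphi^1_x\Big)\Big].
\end{equation}
We write $\bar\varphi=|\Lambda|^{-1}\sum_x\varphi_x$. The \emph{spontaneous magnetisation} and the \emph{long-range order parameter} are
\begin{equation}
M_+(\nu)=\lim_{H\downarrow0}\limsup_{N\to\infty}\langle\varphi_0^1\rangle_{\nu,H,N},
\qquad
\sigma_+(\nu)=\limsup_{N\to\infty}\langle|\bar\varphi|^2\rangle_{\nu,0,N}^{1/2}.
\end{equation}
We define $M_-$ and $\sigma_-$ in the same way with $\liminf$. The limits in $H$ exist by monotonicity.

Let $\hat\varphi(k)=\sum_xe^{ik\cdot x}\varphi_x$, and let $\lambda(k)$ be the Fourier multiplier of $-\Delta$. Since $L$ is even, the \emph{infrared bound} \cite{FSS76} gives, for all $\nu$ and $H$,
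\begin{equation}\label{e:IR}
\langle|\hat\varphi(k)|^2\rangle_{\nu,H,N}\le n|\Lambda|/\lambda(k)\qquad(k\ne0).
\end{equation}

Let $\gamma=\frac{n+2}{n+8}$. For small $g$, a critical value $\nu_c$ is constructed in \cite{BBS-phi4}. It is proved there that the susceptibility at $\nu_c+t$ is finite for small $t>0$, and is asymptotic to a multiple of $t^{-1}(\log t^{-1})^\gamma$. In particular, $\sigma_\pm(\nu_c+t)=0$ for small $t>0$.

\subsection{Renormalisation group input}

We need only the massless case of the construction, and only scales below $N$.

\subsubsection{Covariance decomposition}

There are positive semi-definite, translation invariant covariances $C_l$ on $\Z^4$ with $\sum_{l\ge1}\hat C_l(k)=1/\lambda(k)$ for $k\ne0$, such that \cite{Bau13,BBS3}
\begin{equation}\label{e:cov}
C_{l;x,y}=0\ \text{ if } |x-y|\ge\tfrac12L^l,
\qquad
|\nabla_x^\alpha\nabla_y^{\alpha'}C_{l;x,y}|\le c\,L^{-(l-1)(2+|\alpha|+|\alpha'|)}.
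\end{equation}
Here $c$ is independent of $l$ and $L$. For $l<N$ we regard $C_l$ as a covariance on $\Lambda$. Gaussian fields always have $n$ independent components.

\subsubsection{Coordinates and norms}

At scale $j$, the torus is paved by the set $\Bcal$ of blocks of side $L^j$. A \emph{polymer} $Y$ is a union of blocks, and $|Y|$ is the number of its blocks. Blocks at $\ell^\infty$ distance one are adjacent, and this defines connectedness. We write $Y^\Box$ for the union of the connected polymers of at most $16$ blocks which intersect $Y$.

A triple $V=(g,z,\mu)$ determines
\begin{equation}
V(B)=\sum_{x\in B}\Big(\tfrac14g|\varphi_x|^4+\tfrac12L^{-2j}\mu|\varphi_x|^2+\tfrac12z\,\varphi_x\cdot(-\Delta\varphi)_x\Big)
\end{equation}
and $I_j(B)=e^{-V(B)}(1+W_j(B))$. Here $W_j$ is an explicit quadratic function of $V$, and $W_0=0$. The second coordinate $K$ assigns to each connected polymer $Y$ a real function $K(Y)$ of the field on $Y^\Box$. The two coordinates are combined as
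\begin{equation}\label{e:circ}
I_j\circ K=\sum_X\ \prod_{B\not\subset X}I_j(B)\prod_{Y\text{ component of }X}K(Y),
\end{equation}
where the sum is over all polymers, including the empty one. The flow is expressed in variables $\check V=(\check g,\check z,\check\mu)$, related to $V$ by a change of variables with $V=\check V+O(|\check V|^2)$ uniformly in $j$, and with $V=\check V$ at $j=0$. We write $|\check V|$ for the maximum norm.

Given $g_0>0$, let $\gt_0=g_0$ and $\gt_{j+1}=\gt_j-\beta_j\gt_j^2$. The coefficients $\beta_j\ge0$ are those of \cite{BBS-phi4}, and they obey
\begin{equation}\label{e:beta}
\lim_{j\to\infty}\beta_j=\frac{(n+8)\log L}{8\pi^2}.
\end{equation}
Thus, for small $g_0$, we have $\frac12\gt_j\le\gt_{j+1}\le\gt_j$ and $\sum_j\gt_j^2=O(g_0)$.

The two field sizes are $\ell_j=\ell_0L^{-j}$ and $h_j=k_0\gt_j^{-1/4}L^{-j}$. The constant $k_0$ is fixed and small. The constant $\ell_0$ is only required to be large depending on $L$ \cite[Section~1.3]{BS4}, and we take $\ell_0\ge L^3$. For a fixed integer $p\ge4$, let
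\begin{equation}
\|f\|_{\Phi(\mathfrak h)}=\mathfrak h^{-1}\sup_x\sup_{|\alpha|\le p}L^{j|\alpha|}|\nabla^\alpha f_x|.
\end{equation}
The semi-norm $\|f\|_{\Phi(X,\mathfrak h)}$ is the infimum of this norm over functions that equal $f$ on $X$. In $\|f\|_{\tilde\Phi(X,\mathfrak h)}$, the functions may also differ from $f$ on $X$ by a polynomial of degree at most one. The \emph{large-field regulator} is
\begin{equation}
\tilde G_j(Y,\varphi)=\exp\Big[\tfrac12\sum_{B\subset Y}\|\varphi\|^2_{\tilde\Phi(B^\Box,\ell_j)}\Big].
\end{equation}

We use one property of the $T_\varphi(\mathfrak h)$ semi-norm of \cite{BS1}. If $F$ depends only on the field in $X$, then
\begin{equation}\label{e:Tphi}
\frac1{r!}\Big|\frac{d^r}{ds^r}\Big|_{s=0}F(\varphi+sf)\Big|\le\|F\|_{T_\varphi(\mathfrak h)}\|f\|^r_{\Phi(X,\mathfrak h)}\qquad(0\le r\le6).
\end{equation}
We write $\|K\|_j$ for the $\mathcal W_j$ norm of \cite{BS5}. By its definition, there is a $\theta>0$, independent of $L$, such that for connected $Y$ and \emph{every} $\varphi$,
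\begin{equation}\label{e:Knorm}
\begin{aligned}
\|K(Y)\|_{T_0(\ell_j)}&\le\|K\|_j\,\gt_j^{\,\theta(|Y|-16)_+},\\
\|K(Y)\|_{T_\varphi(h_j)}&\le\|K\|_j\,\gt_j^{\,-9/4+\theta(|Y|-16)_+}\,\tilde G_j(Y,\varphi).
\end{aligned}
\end{equation}
We may decrease $\theta$, and we assume that $\theta\le\frac1{500}$.

\subsubsection{The renormalisation group map}

The next theorem collects the results that we quote. Part (i) is from \cite[Proposition~4.1]{BS4}. Part (ii) is the main result of \cite{BS5}, in the variables of \cite{BBS3,BBS-log}. Part (iii) is the construction of the critical trajectory in \cite{BBS-log}. These papers are written for a supersymmetric model, and the version for $n\ge1$ is in \cite[Sections~3--4]{BBS-phi4}.

\begin{theorem}[Bauerschmidt, Brydges, Slade]\label{thm:RG}
Let $n\ge1$, let $C_{\mathcal D}$ and $L$ be sufficiently large, and let $g_0>0$ be sufficiently small. There are constants $\mathsf a,\mathsf C$, independent of $g_0,j,N$, such that the following statements hold with
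\[
\mathbb D_j=\big\{(\check V,K):C_{\mathcal D}^{-1}\gt_j<\check g<C_{\mathcal D}\gt_j,\ \ |\check z|,|\check\mu|<C_{\mathcal D}\gt_j,\ \ \|K\|_j<\mathsf a\gt_j^3\big\}.
\]
(i) On $\mathbb D_j$, the function $W_j(B)$ is a polynomial of degree at most six in the field on $B^\Box$, and $\|W_j(B)\|_{T_0(\ell_j)}\le\mathsf C\gt_j^2$.

\smallskip\noindent
(ii) For $j+1<N$, there is a differentiable map $(\check V,K)\mapsto(\check V_+,K_+)$ on $\mathbb D_j$ such that the convolution of $I_j\circ K$ with the Gaussian measure of covariance $C_{j+1}$ is a positive constant times $I_{j+1}\circ K_+$. It has the form
\begin{equation}\label{e:map}
\begin{aligned}
\check g_+&=\check g-\beta_j\check g^2+r^g,\qquad\qquad \check z_+=\check z+a_j\check g^2+r^z,\\
\check\mu_+&=L^2(1-\gamma\beta_j\check g)\check\mu+(n+2)L^{2(j+1)}C_{j+1;0,0}\,\check g+a_j'\check g^2+a_j''\check g\check z+r^\mu,
\end{aligned}
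\end{equation}
with bounded coefficients $a_j,a_j',a_j''$. The remainders $r=(r^g,r^z,r^\mu)$ and $K_+$ obey $|r|\le\mathsf C\gt_j^3$, $\|K_+\|_{j+1}<\mathsf a\gt_{j+1}^3$, and
\begin{equation}\label{e:deriv}
\|\partial_{\check V}r\|,\ \|\partial_{\check V}K_+\|\le\mathsf C\gt_j^2,\qquad\|\partial_Kr\|\le\mathsf C,\qquad\|\partial_KK_+\|\le1.
\end{equation}
When the map is iterated from $K_0=0$, the values $\check V_j$ with $j<N$ do not depend on $N$.

\smallskip\noindent
(iii) There are $z_0,\nu_0=O(g_0)$ such that the trajectory $(\check V_j^c,K_j^c)$ started at $\check V_0^c=(g_0,z_0,\nu_0)$, $K_0^c=0$ remains in $\mathbb D_j$ at all scales, with
\begin{equation}\label{e:margin}
\tfrac12\gt_j\le\check g_j^c\le2\gt_j,\qquad|\check z_j^c|,\ |\check\mu_j^c|\le\tfrac12C_{\mathcal D}\gt_j.
\end{equation}
For each small $g>0$ there is a $g_0$ with $g_0=g(1+z_0)^2$, and $\nu_c=\nu_0/(1+z_0)$.
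\end{theorem}

The factor $\frac12$ in front of $C_{\mathcal D}$ in \eqref{e:margin} is obtained by enlarging $C_{\mathcal D}$. We set $\Theta=4n(-\Delta_{\Z^4})^{-1}_{0,0}$ and take $C_{\mathcal D}\ge4+2\Theta$.

\smallskip\noindent\emph{Conventions.} We choose $L$ large, then $g$ small, and finally $N$ large depending on everything else. Constants $C,c>0$ and implicit constants may depend on $n$ and $L$, but not on $g,t,j,N$. The constants $c_0,c_1,c_2,\delta$ are also independent of $L$.

\subsection{Overview of the proof}

At $\nu=\nu_c-t$, the trajectory separates from the critical one in the $\mu$ direction. The difference $d_j$ is of order $tL^{2j}j^{-\gamma}$. We stop when $d_j$ is comparable to $g_j$, which is of order $1/j$, so that Theorem~\ref{thm:RG} still applies. After first-order averaging over the next few scales, the potential is a multiple of $(|\varphi|^2-m^2)^2$ plus a constant, where $m^2=d_j/(g_jL^{2j})$. Since $j$ is of order $\log t^{-1}$, this $m^2$ has the predicted order $t(\log t^{-1})^{1-\gamma}$.

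The difficulty is that the well is shallow: its depth is of order $g_j$ per block. Every error must therefore be $o(g_j)$ per block. Neither bound in \eqref{e:Knorm} achieves this alone, since the first holds only at $\varphi=0$ and the second gives only $g_j^{3/4}$. Together they give a bound of order $g_j^{5/4}(1+L^{2j}|\varphi|^2)$, capped at $g_j^{3/4}$, and the quartic term absorbs this when $\varphi$ is large. The remaining cost involves only gradients, and is integrable against the massless Gaussian measure.

It follows that the coarse-grained spin has length close to $m$ on most blocks. The infrared bound shows that it is also close to $\bar\varphi$, and this determines the magnetisation.

\section{Main results}\label{sec:main}

We first state the main theorem, and then the three propositions on which it rests.

\subsection{The magnetisation}

\begin{theorem}\label{thm:main}
Let $n\ge1$, let $L$ be a sufficiently large even integer, and let $g>0$ be sufficiently small. Let $Q$ be any one of $M_+,M_-,\sigma_+,\sigma_-$.

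\smallskip\noindent
(i) $Q(\nu)>0$ for every $\nu<\nu_c$.

\smallskip\noindent
(ii) $Q(\nu_c)=0$.

\smallskip\noindent
(iii) There is a constant $\mathsf B>0$, the same for all four choices of $Q$, such that
\begin{equation}
Q(\nu_c-t)\sim\mathsf B\,t^{1/2}(\log t^{-1})^{3/(n+8)}\qquad(t\downarrow0).
\end{equation}
As $g\downarrow0$,
\begin{equation}\label{e:amp}
\mathsf B^2=\Big(\frac{n+8}{16\pi^2}\Big)^{6/(n+8)}g^{-(n+2)/(n+8)}\,(1+O(g)).
\end{equation}
\end{theorem}

Weak coupling is needed for Theorem~\ref{thm:RG}. We make no claim about the decay of truncated correlations in the ordered phase.

\subsection{The flow below the critical point}

Let $\nu=\nu_c-t$ with $t\ge0$, and let $t_0=(1+z_0)t$. From now until Section~\ref{sec:concl}, we replace the field by $(1+z_0)^{1/2}\varphi$ and absorb the same factor into $H$. The measure becomes a multiple of
\begin{equation}\label{e:rescaled}
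e^{-\frac12(\varphi,-\Delta\varphi)-V_0(\Lambda)+H|\Lambda|\bar\varphi^1}d\varphi,
\qquad V_0=(g_0,z_0,\nu_0-t_0).
\end{equation}
Let $(\check V_j,K_j)$ be the trajectory started at $(V_0,0)$. We write $V_j=(g_j,z_j,\mu_j)$ for the untransformed variables, and $d_j=\check\mu_j^c-\check\mu_j$.

\begin{prop}\label{prop:flow}
(i) For $0<t_0\le\Theta g_0$, there is a scale $J=J(t)$ such that $(\check V_j,K_j)\in\mathbb D_j$ for $j\le J$, and
\begin{equation}\label{e:stop}
\frac{\Theta}{4L^2}\gt_J\le d_J\le\Theta\gt_J.
\end{equation}
If $t_0=\Theta g_0$ then $J=0$.

\smallskip\noindent
(ii) If $j=J(t)$, or if $t=0$ and $j$ is arbitrary, then $\frac13\gt_j\le g_j\le3\gt_j$ and
\begin{equation}\label{e:tadpole}
\mu_j+(n+2)g_jL^{2j}\sum_{l>j}C_{l;0,0}=-d_j+O(\gt_j^2).
\end{equation}
(iii) As $t\downarrow0$, we have $J\to\infty$ and, with $\mathsf B$ as in \eqref{e:amp},
\begin{equation}\label{e:masym}
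(1+z_0)\frac{d_J}{g_JL^{2J}}\sim\mathsf B^2t(\log t^{-1})^{6/(n+8)}.
\end{equation}
\end{prop}

We call a pair $(t,j)$ as in part (ii) \emph{admissible}. For an admissible pair, we drop the subscript $j$ from $V,W,I,K$, and write
\begin{equation}
b=L^j,\qquad\eps=\gt_j,\qquad\ell=\ell_j,\qquad m^2=\frac{d_j}{g_jb^2},\qquad Z=I\circ K.
\end{equation}
Then $0\le b^2m^2\le3\Theta$. The function $Z$ is positive, since it is a positive multiple of a Gaussian convolution of $e^{-V_0(\Lambda)}$.

\subsection{Stability estimates}

Fix a point $x_B$ in each block $B$, and let $B^*$ be the set of sites within $\ell^\infty$ distance $(20+2p)b$ of $B$. With forward differences, we define
\begin{equation}
A_B(\varphi)=\ell^{-1}|\varphi_{x_B}|,\qquad
D_B(\varphi)^2=\ell^{-2}b^{-4}\sum_{x\in B^*}\sum_{1\le|\alpha|\le p+4}b^{2|\alpha|}|\nabla^\alpha\varphi_x|^2,
\end{equation}
and $|\varphi|_B=A_B(\varphi)+D_B(\varphi)$. Adding a constant to $\varphi$ does not change $D_B$.

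With $c_0$ from Lemma~\ref{lem:sob}, let $c_1=c_0^2+1$, $c_2=6+2c_1$ and $\delta=\theta/(4c_1)$. We set
\begin{equation}
\rho=(\delta\log\eps^{-1})^{1/2},\qquad S(\varphi)=\sum_{B\in\Bcal}(D_B(\varphi)-\rho)_+^2.
\end{equation}
For small $g$, the number $\rho$ is large, and any fixed power of $\rho$ is negligible compared with any fixed negative power of $\eps$. The \emph{truncated potential} is
\begin{equation}
U_B(\varphi)=\begin{cases}\min\{V(B,\varphi),\eps\rho\}&D_B(\varphi)\le2\rho\\ \eps\rho&D_B(\varphi)>2\rho.\end{cases}
\end{equation}

\begin{prop}\label{prop:stab}
Let $(t,j)$ be admissible.

\smallskip\noindent
(i) For every field $\varphi$,
\begin{equation}\label{e:upper}
\log Z(\varphi)\le-\sum_BU_B(\varphi)+\eps^{6/5}|\Bcal|+c_2S(\varphi).
\end{equation}
(ii) If $|\varphi|_B\le\rho$ for every $B$, then
\begin{equation}\label{e:lower}
\log Z(\varphi)\ge-\sum_BV(B,\varphi)-82\eps^{6/5}|\Bcal|.
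\end{equation}
\end{prop}

\subsection{The coarse-grained spin}\label{sec:cg}

Let $R$ be the smallest power of $L$ with $R\ge\rho^5$, and define $j'$ by $L^{j'}=Rb$. Let $\zeta_0,\zeta,\xi$ be independent centred Gaussian fields on $\Lambda$, with covariances
\begin{equation}
\sum_{l\le j}C_l,\qquad\sum_{j<l\le j'}C_l,\qquad\Gamma,
\end{equation}
where $\hat\Gamma(0)=0$ and $\hat\Gamma(k)=\sum_{l>j'}\hat C_l(k)$ for $k\ne0$. We write $P,E$ for their law and expectation. Let $y\in\R^n$ have Lebesgue measure, and set
\begin{equation}
\phi=y+\xi,\qquad\varphi=\phi+\zeta+\zeta_0.
\end{equation}
The image of $dy\,dP$ under $\varphi$ is a multiple of $e^{-\frac12(\varphi,-\Delta\varphi)}d\varphi$. Indeed, the variances of each nonzero mode add up to $1/\lambda(k)$, and the zero mode has Lebesgue measure.

Let $\Pb_H$ be the probability measure proportional to $e^{-V_0(\Lambda,\varphi)+H|\Lambda|\bar\varphi^1}dy\,dP$, with expectation $\Ex_H$. Under $\Pb_H$, the field $\varphi$ has the law \eqref{e:rescaled}. The field $\phi$ is the \emph{coarse-grained spin}. We measure its distance from the sphere of radius $m$ by
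\begin{equation}
\psi(a)=\min\{1,\,b^4(|a|^2-m^2)^2\}\qquad(a\in\R^n).
\end{equation}

\begin{prop}\label{prop:LD}
There is a constant $C_1$ such that, for each admissible pair, there is a $\kappa>0$ for which the event
$\mathcal E=\{|\Bcal|^{-1}\sum_B\psi(\phi_{x_B})\ge C_1/\rho\}$
obeys $\Pb_0(\mathcal E)\le e^{-\kappa|\Lambda|}$ for all large $N$.
\end{prop}

\section{Proof of Proposition~\ref{prop:flow}}\label{sec:flow}

\begin{proof}[Proof of (i)]
Let $J$ be the first scale at which $d_j\ge\Theta\gt_j/(4L^2)$. Since $d_0=t_0$, we have $J=0$ when $t_0=\Theta g_0$. Let $\mathsf C'=\mathsf C+\mathsf C^2$. We prove by induction on $j\le J$ that $(\check V_j,K_j)\in\mathbb D_j$, that $0<d_j\le\Theta\gt_j$, and that
\begin{equation}\label{e:ind}
\|K_j-K_j^c\|_j\le\mathsf C\gt_j^2d_j,\qquad
|\check g_j-\check g_j^c|,\ |\check z_j-\check z_j^c|\le\mathsf C'\gt_j^2d_j.
\end{equation}
These statements hold at $j=0$. Suppose that they hold at some $j<J$.

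Then $|\check V_j-\check V_j^c|=d_j$. The domain $\mathbb D_j$ is convex, so by \eqref{e:deriv} the two values of $r$ differ by at most $\mathsf C'\gt_j^2d_j$. We subtract the two instances of \eqref{e:map}, and obtain
\begin{gather}
\|K_{j+1}-K_{j+1}^c\|_{j+1}\le2\mathsf C\gt_j^2d_j,\qquad
|\check g_{j+1}-\check g^c_{j+1}|,\ |\check z_{j+1}-\check z^c_{j+1}|\le3\mathsf C'\gt_j^2d_j,\\
d_{j+1}=L^2d_j\big(1-\gamma\beta_j\check g_j^c+O(\gt_j^2)\big).\label{e:drec}
\end{gather}
In particular, $\frac12L^2d_j\le d_{j+1}\le2L^2d_j$. Thus $\gt_{j+1}^2d_{j+1}\ge3\gt_j^2d_j$, which advances \eqref{e:ind}. Since $j<J$, we also have $d_{j+1}\le\frac12\Theta\gt_j\le\Theta\gt_{j+1}$. By \eqref{e:margin} and the bound on $K_+$, the new point lies in $\mathbb D_{j+1}$. This advances the induction. The geometric growth of $d_j$ shows that $J$ is finite, and \eqref{e:stop} follows.
\end{proof}

\begin{proof}[Proof of (ii)]
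On the critical trajectory, \eqref{e:map} gives
\begin{equation}
L^{-2(l+1)}\check\mu^c_{l+1}-L^{-2l}\check\mu_l^c=(n+2)C_{l+1;0,0}\,\check g_l^c+O(L^{-2l}\gt_l^2).
\end{equation}
We sum over $l\ge j$, and use \eqref{e:cov}, $L^{-2l}\check\mu_l^c\to0$, and $|\check g_l^c-\check g_j^c|\le C(l-j)\gt_j^2$. The result is
\begin{equation}
\check\mu_j^c=-(n+2)\check g_j^cL^{2j}\sum_{l>j}C_{l;0,0}+O(\gt_j^2).
\end{equation}
By \eqref{e:ind} and $V=\check V+O(|\check V|^2)$, we have $g_j=\check g_j^c+O(\gt_j^2)$ and $\mu_j=\check\mu_j^c-d_j+O(\gt_j^2)$. Both claims follow.
\end{proof}

\begin{proof}[Proof of (iii)]
Since $d_j\le(2L^2)^jt_0$, we have $J\to\infty$ as $t\downarrow0$. By \eqref{e:map} and \eqref{e:drec}, for $j<J$,
\begin{equation}
\frac{d_{j+1}}{d_j}=L^2\Big(\frac{\check g^c_{j+1}}{\check g_j^c}\Big)^{\gamma}(1+e_j(t)),\qquad|e_j(t)|\le C\gt_j^2.
\end{equation}
For fixed $j$, the ratio $d_j/t_0$ converges as $t\downarrow0$, because the maps are differentiable. The limit is nonzero, since $d_j\ge t_0$. Hence $e_j(t)$ converges. By dominated convergence, $\prod_{j<J}(1+e_j(t))$ tends to a limit $\mathfrak c=1+O(g_0)$. Therefore
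\begin{equation}\label{e:dJ}
d_J\sim\mathfrak c\,t_0L^{2J}(\check g_J^c/g_0)^\gamma.
\end{equation}

By \eqref{e:map}, $1/\check g_{j+1}^c=1/\check g_j^c+\beta_j+O(\gt_j)$. With \eqref{e:beta}, this gives $\check g_j^c\sim8\pi^2/((n+8)j\log L)$. Comparison of \eqref{e:dJ} with \eqref{e:stop} now shows that $2J\log L\sim\log t^{-1}$. Thus
\begin{equation}
g_J\sim\check g_J^c\sim\frac{16\pi^2}{(n+8)\log t^{-1}}.
\end{equation}
Since $1-\gamma=\frac6{n+8}$, we obtain \eqref{e:masym} with $\mathsf B^2=(1+z_0)^2\,\mathfrak c\,g_0^{-\gamma}(\frac{n+8}{16\pi^2})^{1-\gamma}$. This constant obeys \eqref{e:amp}.
\end{proof}

\section{Proof of Proposition~\ref{prop:stab}}\label{sec:stab}

\subsection{Bounds on $V$ and $I$}

By Lemma~\ref{lem:sob}, for $x\in B$ we have $|\varphi_x-\varphi_{x_B}|+b^2|\Delta\varphi_x|\le C\ell D_B$. Also, $b\ell=\ell_0$ and $|\mu_j|,|z_j|\le C\eps$. With Theorem~\ref{thm:RG}(i) and \eqref{e:Tphi}, it follows that
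\begin{gather}
|V(B,\varphi)|\le C\eps(1+|\varphi|_B)^4,\qquad|W(B,\varphi)|\le C\eps^2(1+|\varphi|_B)^6,\label{e:VW}\\
|V(B,\varphi)-V(B,\varphi')|\le C\eps(1+|\varphi|_B+|\varphi'|_B)^3|\varphi-\varphi'|_B.\label{e:Vlip}
\end{gather}

Let $C_0$ be a large constant. If $A_B\ge C_0(1+D_B)$, then $|\varphi_x|\ge\frac12\ell A_B$ throughout $B$, and the quartic term dominates $V(B)$. In this case, $\log(1+|W|)\le C|W|^{2/3}\le C\eps^{4/3}A_B^4$. Thus
\begin{equation}\label{e:largeA}
V(B)\ge c\eps A_B^4,\qquad\log|I(B)|\le-c\eps A_B^4\qquad\text{if }A_B\ge C_0(1+D_B).
\end{equation}
If $A_B<C_0(1+D_B)$, we discard the quartic term and bound the other terms in terms of $D_B$. The two cases together give, for all $\varphi$,
\begin{equation}\label{e:allphi}
V(B)\ge-C\eps(1+D_B^2),\qquad|I(B)|\le2e^{D_B^2}.
\end{equation}
In particular,
\begin{equation}\label{e:U}
U_B\ge-C\eps(1+D_B^2),\qquad|U_B|\le C\eps\rho^2.
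\end{equation}

\subsection{Bound on $K$}

Let $Y$ be connected. We apply Taylor's theorem at second order to $s\mapsto K(Y,s\varphi)$. By \eqref{e:Tphi},
\begin{equation}
|K(Y,\varphi)|\le\|K(Y)\|_{T_0(\ell)}\big(1+\|\varphi\|_{\Phi(Y^\Box,\ell)}\big)
+\sup_{0\le s\le1}\|K(Y)\|_{T_{s\varphi}(h_j)}\|\varphi\|^2_{\Phi(Y^\Box,h_j)}.
\end{equation}
We have $\ell/h_j=(\ell_0/k_0)\eps^{1/4}$, and $\tilde G_j(Y,s\varphi)\le\tilde G_j(Y,\varphi)$. Since $\|K\|_j<\mathsf a\eps^3$, this estimate and \eqref{e:Knorm} give
\begin{equation}
|K(Y,\varphi)|\le C\eps^{\theta(|Y|-16)_+}\min\Big\{\eps^{5/4}\big(1+\|\varphi\|^2_{\Phi(Y^\Box,\ell)}\big),\,\eps^{3/4}\Big\}\,\tilde G_j(Y,\varphi).
\end{equation}
Let $k_B=\min\{\eps^{5/4}(1+A_B^2),\eps^{3/4}\}$. By Lemma~\ref{lem:sob} and $1+D_B^2\le e^{D_B^2}$,
\begin{equation}
|K(Y,\varphi)|\le C\eps^{\theta(|Y|-16)_+}\Big(\max_{B\subset Y}k_B\Big)\prod_{B\subset Y}e^{c_1D_B^2}.
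\end{equation}

Let $E_B=\exp[2c_1(D_B-\rho)_+^2]$. By the choice of $\delta$, we have $e^{c_1D_B^2}\le e^{2c_1\rho^2}E_B=\eps^{-\theta/2}E_B$. Since $16\theta<\frac1{30}$, it follows that
\begin{equation}\label{e:Kbd}
|K(Y,\varphi)|\le\omega(Y)\,e^{-2|Y|}\,\eps^{-1/30}\Big(\max_{B\subset Y}k_B\Big)\prod_{B\subset Y}E_B,
\qquad\omega(Y)=Ce^{2|Y|}\eps^{\theta|Y|/2}.
\end{equation}
The number of connected polymers of a given size which contain a given block grows at most exponentially in the size. Thus, for small $g$,
\begin{equation}\label{e:omega}
\sum_{Y\supset B}\omega(Y)\le1.
\end{equation}

\subsection{The upper bound}

\begin{proof}[Proof of Proposition~\ref{prop:stab}(i)]
Let $I^*_B=\max\{|I(B)|,e^{-1}E_B\}$. We take absolute values in \eqref{e:circ} and drop the condition that components do not touch. With \eqref{e:Kbd}--\eqref{e:omega}, this gives
\begin{equation}
Z\le\prod_BI_B^*\ \exp\Big[\sum_{Y}\frac{|K(Y)|}{\prod_{B\subset Y}I_B^*}\Big]
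\le\exp\sum_B\big(\log I_B^*+\eps^{-1/30}k_B\big).
\end{equation}
It suffices to show that, for each block,
\begin{equation}\label{e:block}
\log I_B^*+\eps^{-1/30}k_B+U_B\le\eps^{6/5}+c_2(D_B-\rho)_+^2.
\end{equation}

\smallskip\noindent\emph{Case $D_B>2\rho$.}
Here $(D_B-\rho)^2\ge\frac14D_B^2\ge\rho^2$. By \eqref{e:allphi}, $\log I_B^*\le(5+2c_1)(D_B-\rho)^2$. The other two terms on the left-hand side of \eqref{e:block} add up to at most $2\le(D_B-\rho)^2$.

\smallskip\noindent\emph{Case $D_B\le2\rho$ and $A_B\le\rho^2$.}
By \eqref{e:VW}, $|V(B)|\le1$ and $|W(B)|\le C\eps^2\rho^{12}$. Therefore
\[
\log I_B^*\le-V(B)+C\eps^2\rho^{12}+\log E_B.
\]
Also, $U_B\le V(B)$ and $\eps^{-1/30}k_B\le2\rho^4\eps^{73/60}$. Since $\frac{73}{60}>\frac65$, this gives \eqref{e:block}.

\smallskip\noindent\emph{Case $D_B\le2\rho$ and $A_B>\rho^2$.}
Now \eqref{e:largeA} applies. With $s=\min\{c\eps A_B^4,1\}$, it gives $\log I_B^*\le-s+\log E_B$. Moreover,
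\[
\eps^{-1/30}k_B\le\min\{2\eps^{6/5}A_B^2,\eps^{2/3}\}\le\tfrac12s,\qquad U_B\le\eps\rho\le\tfrac12s.
\]
This proves \eqref{e:block} in the last case.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Proposition~\ref{prop:stab}(ii)]
By hypothesis, $E_B=1$ and $k_B\le2\rho^2\eps^{5/4}$. By \eqref{e:VW}, $I(B)\ge e^{-V(B)-\eps^{6/5}}\ge e^{-1}$. We write $Z=\Xi\prod_BI(B)$. Then $\Xi$ is the partition function of a gas of non-touching connected polymers, with real activities $z(Y)=K(Y)/\prod_{B\subset Y}I(B)$. By \eqref{e:Kbd}, $|z(Y)|e^{|Y|}\le\eps^{6/5}\omega(Y)$.

Let $a(Y)=81\eps^{6/5}|Y|$. A polymer that intersects or touches $Y'$ contains one of at most $81|Y'|$ blocks. Hence, by \eqref{e:omega}, the sum of $|z(Y)|e^{a(Y)}$ over such polymers is at most $a(Y')$. This is the Koteck\'y--Preiss condition \cite{KP86}. It implies that $\log\Xi$ is a convergent sum over clusters, in which the clusters incompatible with $Y'$ contribute at most $a(Y')$ in absolute value. Every cluster is incompatible with some single block. Therefore $|\log\Xi|\le81\eps^{6/5}|\Bcal|$, and \eqref{e:lower} follows.
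\end{proof}

\section{Proof of Proposition~\ref{prop:LD}}\label{sec:LD}

We integrate out $\zeta_0$ by means of Theorem~\ref{thm:RG}(ii). Under $\Pb_0$, the triple $(y,\xi,\zeta)$ then has law
\begin{equation}\label{e:law}
\mathcal Z^{-1}Z(y+\xi+\zeta)\,dy\,dP,\qquad\mathcal Z=\int_{\R^n}E\,Z(y+\xi+\zeta)\,dy.
\end{equation}
We bound $\mathcal Z$ from below, and the contribution of $\mathcal E$ from above. The leading term in both bounds is
\begin{equation}
e_*=E\,V(B,y_*+\zeta),\qquad y_*=(m,0,\dots,0).
\end{equation}
By \eqref{e:VW} and Lemma~\ref{lem:gauss}(i), $|e_*|\le C\eps$. We write $E_\zeta$ for the expectation over $\zeta$ alone.

\subsection{The effective potential}

\begin{lemma}\label{lem:eff}
For every field $\phi$ and every block $B$,
\begin{equation}\label{e:eff}
E_\zeta U_B(\phi+\zeta)\ge e_*+\tfrac1{12}\eps\,\psi(\phi_{x_B})-C\eps\rho^{-1}-C\eps\rho^2D_B(\phi)^2.
\end{equation}
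\end{lemma}

\begin{proof}
Let $a=\phi_{x_B}$ and $D=D_B(\phi)$. By \eqref{e:U} and Lemma~\ref{lem:gauss}(i), the negative part of $U_B(\phi+\zeta)$ has expectation at most $C\eps(1+D^2)$. If $D>1/\rho$, then $1+D^2\le2\rho^2D^2$, and \eqref{e:eff} follows. We may therefore assume that $D\le1/\rho$.

Let $A_0$ be a large constant, and suppose that $A_B(\phi)>A_0$. With probability at least $\frac12$ we have $|\zeta|_B\le1$. On that event, \eqref{e:largeA} gives $U_B(\phi+\zeta)\ge\eps\min\{c(A_0-1)^4,\rho\}$. The negative part contributes at most $C\eps$, with $C$ independent of $A_0$. Thus, for $A_0$ large and $g$ small, $E_\zeta U_B\ge e_*+\eps$. This is sufficient.

Suppose finally that $A_B(\phi)\le A_0$. By \eqref{e:VW}, $E_\zeta V(B,\phi+\zeta)^2\le C\eps^2$. At the field $\phi+\zeta$,
\[
V(B)-U_B\le\frac{V(B)^2}{\eps\rho}+|V(B)|\,\mathbf 1\{D_B(\zeta)>\rho\},
\]
and the right-hand side has expectation at most $C\eps/\rho$ by Lemma~\ref{lem:gauss}(i). By \eqref{e:Vlip}, replacing $\phi$ by the constant field $a$ costs at most a further $C\eps/\rho$.

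Let $v=\sum_{j<l\le j'}C_{l;0,0}$. Since $E|a+\zeta_x|^4=|a|^4+2(n+2)v|a|^2+n(n+2)v^2$,
\begin{equation}
E_\zeta V(B,a+\zeta)=\tfrac14g_jb^4|a|^4+\tfrac12b^2|a|^2\big(\mu_j+(n+2)g_jb^2v\big)+\text{const},
\end{equation}
where the constant does not depend on $a$. By \eqref{e:tadpole} and \eqref{e:cov}, the last bracket equals $-g_jb^2m^2+O(\eps R^{-2})$. Therefore
\begin{equation}
E_\zeta V(B,a+\zeta)=e_*+\tfrac14g_jb^4(|a|^2-m^2)^2+O(\eps R^{-2}).
\end{equation}
Since $g_j\ge\eps/3$, the proof is complete.
\end{proof}

\subsection{Lower bound on the partition function}

\begin{lemma}\label{lem:Zlow}
There is a $c'>0$, independent of $N$, such that $\mathcal Z\ge c'\exp[-(e_*+C\eps/\rho)|\Bcal|]$.
\end{lemma}

\begin{proof}
Let $\mathcal G_B=\{|\zeta|_B\le\rho/2\}$, $\mathcal G=\bigcap_B\mathcal G_B$, and $\mathcal G'=\bigcap_B\{|\xi|_B\le\rho^{-4}\}$. Each of these events is a symmetric convex set. The Gaussian correlation inequality \cite{Roy14} states that a centred Gaussian measure gives an intersection of such sets at least the product of their measures. By Lemma~\ref{lem:gauss}(i), both $P(\mathcal G)$ and $P(\mathcal G')$ are therefore at least $(1-\eps^4)^{|\Bcal|}$.

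Since $Z>0$, we may restrict the integral in \eqref{e:law} to $\mathcal G\cap\mathcal G'$ and $|y-y_*|\le\ell\rho^{-4}$. There, $|y+\xi+\zeta|_B\le\rho$ for every $B$. By \eqref{e:lower} and \eqref{e:Vlip},
\begin{equation}
\log Z(y+\xi+\zeta)\ge-X-C\eps\rho^{-1}|\Bcal|,\qquad X=\sum_BV(B,y_*+\zeta)\,\mathbf 1_{\mathcal G_B}.
\end{equation}
Each term of $X$ is at most $C\eps\rho^4$ in absolute value, and has expectation at most $e_*+C\eps^3$. By Lemma~\ref{lem:gauss}(iii), $Ee^X\le\exp[(e_*+\eps/\rho)|\Bcal|]$. The Cauchy--Schwarz inequality gives
\begin{equation}
E\big(e^{-X}\mathbf 1_{\mathcal G}\big)\ge P(\mathcal G)^2/Ee^X.
\end{equation}
Since $\xi$ and $\zeta$ are independent, these estimates prove the lemma.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Proposition~\ref{prop:LD}]
We first restrict $y$ to a bounded set. Since $0\le(\varphi,-\Delta\varphi)\le16\sum_x|\varphi_x|^2$, comparison with product measures gives
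\begin{equation}\label{e:apriori}
\Ex_0e^{|\Lambda||\bar\varphi|^2}\le\Ex_0e^{\sum_x|\varphi_x|^2}\le e^{C'|\Lambda|},
\end{equation}
where $C'$ depends on $g$ and $\nu$ but not on $N$. Under $\Pb_H$, the vector $\bar\varphi-y=\bar\zeta+\bar\zeta_0$ is independent of $\varphi$, because $y$ has Lebesgue measure. It is a centred Gaussian vector, and each component has variance
\begin{equation}\label{e:zero}
|\Lambda|^{-1}\sum_{l\le j'}\hat C_l(0).
\end{equation}
Hence there is a $y_0$, independent of $N$, such that $\Pb_0(|y|>y_0)$ is exponentially small in $|\Lambda|$.

Next we fix $\phi$. By \eqref{e:upper} and the Cauchy--Schwarz inequality,
\begin{equation}
E_\zeta Z(\phi+\zeta)\le e^{\eps^{6/5}|\Bcal|}\Big(E_\zeta e^{-2\sum_BU_B(\phi+\zeta)}\Big)^{1/2}\Big(E_\zeta e^{2c_2S(\xi+\zeta)}\Big)^{1/2}.
\end{equation}
Here we used the fact that $S$ does not depend on $y$. We apply Lemma~\ref{lem:gauss}(iii) to the first expectation. By \eqref{e:U}, the error is $CR^4\eps^2\rho^4\le\eps/\rho$ per block. On $\mathcal E$, Lemma~\ref{lem:eff} then gives
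\begin{equation}
E_\zeta Z(\phi+\zeta)\le e^{-(e_*+(C_1/12-C)\eps/\rho)|\Bcal|}\;e^{C\eps\rho^2\sum_BD_B(\xi)^2}\Big(E_\zeta e^{2c_2S(\xi+\zeta)}\Big)^{1/2}.
\end{equation}
By the Cauchy--Schwarz inequality and Lemma~\ref{lem:gauss}(ii), the product of the last two factors has expectation at most $2\exp[C(\eps\rho^2R^{-4}+\eps^2)|\Bcal|]$.

We integrate over $|y|\le y_0$ and divide by the bound of Lemma~\ref{lem:Zlow}. The terms $e_*$ cancel, and we obtain
\begin{equation}
\Pb_0(\mathcal E,\,|y|\le y_0)\le C''e^{-(C_1/12-C)\eps\rho^{-1}|\Bcal|},
\end{equation}
with $C''$ independent of $N$. We choose $C_1>12C$. Since $|\Bcal|=b^{-4}|\Lambda|$, the proposition follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:thm}

Let $p_N(H)=|\Lambda|^{-1}\log\Ex_0e^{H|\Lambda|\bar\varphi^1}$, so that $p_N'(H)=\Ex_H\bar\varphi^1$. The function $p_N$ is even and convex, with $p_N(0)=0$. By \eqref{e:apriori}, which holds for every $\nu$, it is bounded on compact sets uniformly in $N$.

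\subsection{The average spin}

\begin{lemma}\label{lem:avg}
For each admissible pair there is an $H_0>0$ such that
\begin{equation}
\limsup_{N\to\infty}\Ex_H\psi(\bar\varphi)\le C/\rho\qquad(0\le H\le H_0).
\end{equation}
\end{lemma}

\begin{proof}
Since $p_N\ge0$, the Cauchy--Schwarz inequality gives $\Pb_H(\mathcal E)^2\le\Pb_0(\mathcal E)e^{p_N(2H)|\Lambda|}$. For $H\le\frac12$, convexity gives $p_N(2H)\le2Hp_N(1)$. By Proposition~\ref{prop:LD}, $\Pb_H(\mathcal E)\to0$ when $H$ is small. By translation invariance,
\begin{equation}\label{e:psi0}
\limsup_{N\to\infty}\Ex_H\psi(\phi_0)\le C_1/\rho.
\end{equation}

The density of $\Pb_H$ with respect to $dy\,dP$ depends only on $\varphi$. The conditional law of $\xi$ given $\varphi$ is therefore given by Gaussian regression. For $k\ne0$, the conditional mean of $\hat\xi(k)$ is $\lambda(k)\hat\Gamma(k)\hat\varphi(k)$, and the conditional variance of each component is at most $|\Lambda|\hat\Gamma(k)$. For the rescaled field, \eqref{e:IR} holds with an extra factor $(1+z_0)^{-1}\le2$. Since $\lambda\hat\Gamma\le1$,
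\begin{equation}
\Ex_H|\xi_0|^2\le\frac n{|\Lambda|}\sum_{k\ne0}\big(2\lambda(k)\hat\Gamma(k)^2+\hat\Gamma(k)\big)\le3n\Gamma_{0,0}\le C(Rb)^{-2}.
\end{equation}
The last inequality is from Lemma~\ref{lem:gauss}(i). With \eqref{e:zero}, this gives $\limsup_N\Ex_H|\phi_0-\bar\varphi|\le C/(Rb)$. Since $|\psi(a)-\psi(a')|\le Cb|a-a'|$, the lemma follows from \eqref{e:psi0}.
\end{proof}

\subsection{Conclusion}\label{sec:concl}

In this section, $M_\pm$ and $\sigma_\pm$ refer to the original field, while $\Ex_H$ and $p_N$ refer to the rescaled one.

\begin{lemma}\label{lem:final}
For every $\nu$, we have $\sigma_\pm\le M_\pm$. If $(t,j)$ is admissible and $Q$ is any of $M_\pm,\sigma_\pm$, then
\begin{equation}\label{e:final}
\Big|\frac{b^2Q(\nu_c-t)^2}{1+z_0}-b^2m^2\Big|\le C\rho^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $H>0$. Consider a subsequence along which $p_N'(H)$ converges, to $u$ say. Since $p_N(H)\le Hp_N'(H)$, Chernoff's bound and $O(n)$ invariance show that $\Pb_0(\bar\varphi\cdot e>u')\to0$ for every unit vector $e$ and every $u'>u$. Finitely many $e$ suffice to conclude that $\Pb_0(|\bar\varphi|>u')\to0$ for every $u'>u$. By \eqref{e:apriori} and Jensen's inequality, $|\bar\varphi|^2$ is uniformly integrable. Hence $\limsup\Ex_0|\bar\varphi|^2\le u^2$ along the subsequence. This proves that $\sigma_\pm\le M_\pm$.

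Now let $(t,j)$ be admissible. Since $b^2m^2\le3\Theta$, we have $b^2|a|^2\ge b^2m^2-C\psi(a)^{1/2}$ for all $a$. Lemma~\ref{lem:avg} with $H=0$ then gives the lower bound in \eqref{e:final} for $\sigma_-$, and hence for all four choices of $Q$. It remains to prove the upper bound for $M_+$.

Fix $H\in(0,H_0)$, and choose a subsequence along which $p_N'(H)$ tends to its $\limsup$. By passing to a further subsequence, we may assume that $p_N$ converges locally uniformly to a convex function $p_\infty$. Let $H'\in(H,H_0)$ be a point at which $p_\infty$ is differentiable. Then $\lim p_N'(H)\le p_\infty'(H')$. By Chernoff's bound, $\bar\varphi^1\to p_\infty'(H')$ in $\Pb_{H'}$-probability.

Given $|\bar\varphi|=r$, the direction $\omega$ of $\bar\varphi$ has density proportional to $e^{H'|\Lambda|r\omega^1}$ on the unit sphere. Therefore $\Ex_{H'}(|\bar\varphi|-\bar\varphi^1)\le C/(H'|\Lambda|)$, and so $|\bar\varphi|\to p_\infty'(H')$ in probability as well. Lemma~\ref{lem:avg} now gives
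\[
\min\{1,\,b^4(p_\infty'(H')^2-m^2)^2\}\le C/\rho<1.
\]
Thus $b^2p_\infty'(H')^2\le b^2m^2+C\rho^{-1/2}$, and we let $H\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(iii) We take $j=J(t)$. By \eqref{e:stop}, $b^2m^2\ge\Theta/(12L^2)$. Also, $\rho\to\infty$ as $t\downarrow0$. Therefore \eqref{e:final} gives $Q(\nu_c-t)^2\sim(1+z_0)m^2$, and the claim follows from \eqref{e:masym}.

(ii) We take $t=0$, so that $m=0$, and let $j\to\infty$ in \eqref{e:final}.

(i) It suffices to consider $\sigma_-$. At every scale, $\rho^2\ge\delta\log g_0^{-1}$. For small $g$, the error in \eqref{e:final} is therefore less than $\Theta/(24L^2)$. This proves positivity when $0<t_0\le\Theta g_0$.

At $t_0=\Theta g_0$, we have $b=1$ and $m^2=\Theta$, so $\sigma_-^2\ge\Theta/2$. For the original field, $\langle|\varphi_0|^2\rangle_{\nu,0,N}\ge\langle|\bar\varphi|^2\rangle_{\nu,0,N}$. The left-hand side is non-increasing in $\nu$, since its derivative is a negative multiple of the variance of $\sum_x|\varphi_x|^2$. Thus $\liminf_N\langle|\varphi_0|^2\rangle_{\nu,0,N}\ge\Theta/2$ whenever $t_0\ge\Theta g_0$. For these $\nu$, Parseval's identity and \eqref{e:IR} give
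\[
\sigma_-(\nu)^2\ge\tfrac12\Theta-n(-\Delta_{\Z^4})^{-1}_{0,0}=\tfrac14\Theta>0.\qedhere
\]
\end{proof}

\appendix
\section{Sobolev and Gaussian estimates}\label{sec:app}

In this appendix, the constants $c$ depend only on $n$ and $p$.

\begin{lemma}\label{lem:sob}
There is a constant $c_0=c_0(n,p)$ such that, for $x\in B^*$ and $1\le|\alpha|\le p$,
\begin{equation}\label{e:sob}
b^{|\alpha|}|\nabla^\alpha\varphi_x|\le c_0\ell D_B(\varphi),\qquad|\varphi_x-\varphi_{x_B}|\le c_0\ell D_B(\varphi),
\end{equation}
and such that, for every block $B$ and polymer $Y$,
\begin{equation}\label{e:sob2}
\|\varphi\|_{\tilde\Phi(B^\Box,\ell)}\le c_0D_B(\varphi),\qquad\|\varphi\|_{\Phi(Y^\Box,\ell)}\le c_0\max_{B\subset Y}|\varphi|_B.
\end{equation}
\end{lemma}

\begin{proof}
On an interval of $s$ sites, $|f_x|^2\le2s^{-1}\sum|f|^2+2s\sum|\nabla f|^2$. We apply this in each of the four coordinates of the cube $B^*$, with $f=\nabla^\alpha\varphi$. This gives the first bound in \eqref{e:sob}. The second follows by summing gradients along a path from $x_B$ to $x$.

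For \eqref{e:sob2}, choose a function $\chi$ which equals $1$ on $Y^\Box$, vanishes at distance at least $b$ from $Y^\Box$, and obeys $|\nabla^\alpha\chi|\le cb^{-|\alpha|}$ for $|\alpha|\le p$. By the Leibniz rule and \eqref{e:sob}, $\|\chi\varphi\|_{\Phi(\ell)}\le c\max_{B\subset Y}|\varphi|_B$. This is the second bound. The first is the case $Y=B$, applied to $\varphi-\varphi_{x_B}$.
\end{proof}

\begin{lemma}\label{lem:gauss}
Let $\zeta,\xi$ be as in Section~\ref{sec:cg}, let $N$ be large, and let $\eta$ be either $\zeta$ or $\xi+\zeta$.

\smallskip\noindent
(i) All moments of $|\eta|_B$ are bounded, and
\begin{gather}
E|\eta|_B^2\le c\ell_0^{-2},\qquad EA_B(\xi)^2\le c\ell_0^{-2}R^{-2},\qquad ED_B(\xi)^2\le c\ell_0^{-2}R^{-4},\label{e:var}\\
P(|\eta|_B>\rho/2)\le\eps^4,\qquad P(|\xi|_B>\rho^{-4})\le\eps^4.\label{e:tail}
\end{gather}
(ii) For $0\le s\le1$,
\begin{equation}
Ee^{2c_2S(\xi+\zeta)}\le2e^{C\eps^2|\Bcal|},\qquad Ee^{s\sum_BD_B(\xi)^2}\le2e^{CsR^{-4}|\Bcal|}.
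\end{equation}
(iii) Suppose that $|f_B|\le u$, and that $f_B$ depends only on the values of $\zeta$ within distance $p+4$ of $B^*$. Then
\begin{equation}
\log Ee^{\sum_Bf_B}\le\sum_BEf_B+\tfrac12(LR)^4u^2|\Bcal|.
\end{equation}
\end{lemma}

\begin{proof}
(i) By \eqref{e:cov}, $E|\nabla^\alpha\zeta_x|^2\le cb^{-2-2|\alpha|}$. The variance of $\nabla^\alpha\xi_x$ is a Riemann sum for a function which is continuous away from $k=0$ and bounded by a multiple of $|k|^{-2}$. As $N\to\infty$, it therefore converges to the corresponding variance for $\sum_{l>j'}C_l$ on $\Z^4$. This is at most $c(Rb)^{-2-2|\alpha|}$, and \eqref{e:var} follows.

A nonnegative Gaussian quadratic form $q$ is $Eq$ times a convex combination of squares of standard normal variables. By Jensen's inequality, $Ee^{q/(4Eq)}\le\sqrt2$. We apply this to $q=A_B^2+D_B^2$, which gives the moment bounds. Since $R\ge\rho^5$, it also bounds both probabilities in \eqref{e:tail} by $\sqrt2\exp(-\ell_0^2\rho^2/c)$. This is at most $\eps^4$ for large $L$, because $\rho^2=\delta\log\eps^{-1}$, $\ell_0\ge L^3$, and $\delta$ is independent of $L$.

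(ii) Let $\Psi$ be either $S(\xi+\zeta)^{1/2}$ or $(\sum_BD_B(\xi)^2)^{1/2}$. When the field changes by $f$, the value of $\Psi$ changes by at most the square root of
\begin{equation}\label{e:sumD}
\sum_BD_B(f)^2\le c\ell_0^{-2}\sum_{1\le|\alpha|\le p+4}b^{2|\alpha|-2}\|\nabla^\alpha f\|_2^2.
\end{equation}
Let $\lambda_\alpha(k)$ be the squared modulus of the Fourier multiplier of $\nabla^\alpha$. For $|\alpha|=1$, we have $\lambda_\alpha\le\lambda$, so $\lambda_\alpha\sum_{l>j}\hat C_l\le1$. For $|\alpha|\ge2$, we bound a Fourier transform by an $\ell^1$ norm and use \eqref{e:cov}, to obtain
\[
\lambda_\alpha(k)\sum_{l>j}\hat C_l(k)\le\sum_{l>j}cL^{4l}L^{-(l-1)(2+2|\alpha|)}\le cL^4b^{2-2|\alpha|}.
\]
By \eqref{e:sumD}, $\Psi$ is therefore a Lipschitz function of a standard Gaussian vector, and the square of its Lipschitz constant is at most $\tau=cL^4\ell_0^{-2}\le cL^{-2}$.

Gaussian concentration gives $P(\Psi>E\Psi+r)\le e^{-r^2/(2\tau)}$. Since $\Psi^2\le2E\Psi^2+2(\Psi-E\Psi)_+^2$, it follows that
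\[
Ee^{s\Psi^2}\le2e^{2sE\Psi^2}\qquad(0\le s\le1/(8\tau)).
\]
For large $L$, this range includes $[0,2c_2]$. By part (i) and the Cauchy--Schwarz inequality, $E\Psi^2\le C\eps^2|\Bcal|$ in the first case. In the second case, $E\Psi^2\le CR^{-4}|\Bcal|$.

(iii) We use the colouring argument of \cite{Jan04}. Colour each block by its position modulo $L^{j'+1}$, so that there are $q=(LR)^4$ colours. The covariance of $\zeta$ vanishes at distances $\frac12L^{j'}$ and above, so the variables $f_B$ of a single colour are independent. H\"older's inequality over the colours gives $Ee^{\sum_Bf_B}\le\prod_B(Ee^{qf_B})^{1/q}$. By Hoeffding's lemma, $\log Ee^{qf_B}\le qEf_B+\frac12q^2u^2$.
\end{proof}

\end{document}
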